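# On the local Gross–Prasad conjecture in characteristic two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the local Gross–Prasad conjecture, for all Bessel models of special orthogonal groups, over local fields of characteristic 2. The argument applies in every positive characteristic, and it also constructs the local Langlands correspondence needed to state the conjecture. We deduce both results from their $p$-adic counterparts, by compactifying the Gross–Prasad variety over $\mathbb Z$ and by bounding levels in terms of conductors uniformly in a family of close fields.

## Introduction

### Bessel models

Let $F$ be a nonarchimedean local field, with a nontrivial additive character $\psi$. A *Gross–Prasad datum* consists of nondegenerate quadratic spaces $W\subset V_0\subset V$, where $W$ is the kernel of a nonzero linear form $\xi$ on $V_0$, and $V=V_0\oplus\mathbb H^r$ with hyperbolic bases $e_j,f_j$. Extend $\xi$ by zero on $\mathbb H^r$.

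Let $U\subset \mathrm{SO}(V)$ be the unipotent radical of the stabilizer of the flag defined by $e_1,\dots,e_r$, and put
$$\nu(u)=\psi\Big(\sum_{j<r}B(ue_{j+1},f_j)+\xi(uf_r)\Big).$$
When $r=0$, the group $U$ is trivial. For irreducible smooth representations $\pi$ of $\mathrm{SO}(V)$ and $\sigma$ of $\mathrm{SO}(W)$, write
$$m(\pi,\sigma)=\dim\operatorname{Hom}_{U\rtimes \mathrm{SO}(W)}(\pi\otimes\sigma,\nu).$$

In characteristic 0, this number is at most one [AGRS10, Wal12a, GGP12]. Mezer [Mez20] proved the same in odd characteristic. The analogue for general linear groups holds in all characteristics, by a close-fields argument of Aizenbud–Avni–Gourevitch [AAG12].

### Root numbers

Gross and Prasad [GP92, GP94, GGP12] predicted when $m(\pi,\sigma)=1$, in terms of the local Langlands correspondence.

Let $\Pi(V)$ be the set of irreducible representations of the groups $\mathrm{SO}(V')$, up to conjugation by $\mathrm O(V')$, where $V'$ runs over the pure inner forms of $V$. A *parameter* for $V$ is a representation $\phi$ of $W_F\times\mathrm{SL}_2(\mathbb C)$ of dimension $2\lfloor\dim V/2\rfloor$. It is symplectic if $\dim V$ is odd. Otherwise it is orthogonal, with determinant the discriminant character $\chi_V$. It is *generic* if $L(s,\operatorname{Ad}\phi)$ is regular at $s=1$.

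Let $A_\phi$ be the component group of the centralizer of $\phi$ in the symplectic or special orthogonal group. The correspondence is a bijection
$$\Pi(V)\longrightarrow\{(\phi,\eta)\mid\eta\in\widehat{A_\phi}\},\qquad\pi\longmapsto(\phi_\pi,\eta_\pi).\tag{$*$}$$
For $V$ of even dimension, $\eta_\pi$ depends on a class $\delta\in F^\times/F^{\times2}$, which specifies a Whittaker datum. Given a Gross–Prasad datum, one takes $\delta$ to be the discriminant of whichever of $V,W$ has odd dimension.

Given parameters for $V$ and $W$, call the symplectic one $M$ and the orthogonal one $N$. Define a character of $A_M\times A_N$ by
$$\chi(a,b)=\varepsilon(M^a\otimes N)\,\varepsilon(M\otimes N^b)\,\det N(-1)^{\dim M^a/2}\,\det N^b(-1)^{\dim M/2},$$
where the superscripts denote $(-1)$-eigenspaces.

Our main result is the following. The case $p=2$ shapes the proof, but the proof is the same for all $p$.

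**Theorem A.** *Let $F$ be a local field of characteristic $p>0$, where $p=2$ is allowed, and fix a Gross–Prasad datum over $F$.*

i) *We have $m(\pi,\sigma)\le1$ for all irreducible $\pi$ and $\sigma$.*

ii) *Fix generic parameters for $V$ and $W$. Among all twists of the datum by $H^1(F,\mathrm{SO}(W))$, exactly one pair $(\pi,\sigma)\in\Pi(V)\times\Pi(W)$ with these parameters has $m(\pi,\sigma)\ne0$. It is the pair with $\eta_\pi\boxtimes\eta_\sigma=\chi$.*

The correspondence used here comes from our second result. Write $\mu$ for the Plancherel measure, and put
$$\Gamma(s,\rho)=\gamma(s,\rho,\psi)\,\gamma(-s,\rho^\vee,\bar\psi).$$
With $n=\dim V$, let $\lambda_V$ be the sum of the characters $|\cdot|^{n/2-j}$ for $0<j<n$, together with $\chi_V$ if $n>0$ is even.

**Theorem B.** *Let $F$ be a local field of positive characteristic. There is a bijection $(*)$ that agrees with the $p$-adic correspondence over close fields, in the sense of 5.4. It is compatible with the Langlands classification. For tempered $\pi$, the parameter $\phi_\pi$ is the only tempered one that satisfies*
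$$\frac{\mu(s,\tau\boxtimes\pi)}{\mu(s,\tau\boxtimes\mathbf 1)}=\frac{\Gamma(s,\phi_\tau\otimes\phi_\pi)}{\Gamma(s,\phi_\tau\otimes\lambda_V)}$$
*for all supercuspidal representations $\tau$ of general linear groups.*

**Remarks.**

1) In characteristic 0, Theorem A.ii) is due to Waldspurger [Wal12b] and Mœglin–Waldspurger [MW12]. We use their theorem, and the results recalled in 4.1 and 4.3, as inputs. These rest on Arthur's classification [Art13], and we inherit its reliance on the twisted weighted fundamental lemma; see [AGIKMS24]. Theorem A.i) is independent of the classification.

2) Ganapathy–Varma [GV17] obtained a correspondence for split classical groups under restrictions on $p$, and Gan–Lomelí [GL18] studied parameters by global methods. Aubert–Moussaoui–Solleveld [AMS22] give a close-fields argument for classical groups under a hypothesis on depths that is uniform in the field. In our argument, 4.5 and 5.2 supply the uniformity.

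3) Taking $\dim W\le1$ in Theorem A.ii) shows that, in a generic packet, the member with trivial $\eta$ is the generic one.

### Idea of proof

We approximate $F$ by increasingly ramified $p$-adic fields $F_i$, following Deligne [Del84] and Kazhdan [Kaz86b]. We use the topological space of Li-Huerta [LH24] that joins the $F_i$ to $F$; Bartling–Ito [BI26] use such families for fundamental lemmas. A statement about a compact part of this space passes from $F$ to $F_i$ for large $i$. Two steps are not of this kind. When $p=2$, they cannot be handled by estimates that involve the valuation of 2, since this valuation tends to infinity.

First, $m(\pi,\sigma)$ depends on infinitely many orbits in the variety $X$ of isometric maps $W\to V$. We compactify $X$ over $\mathbb Z$ so that the group action generates all vector fields tangent to the boundary. The action is then transitive on small balls, uniformly up to the boundary, and we can match all the orbits at once.

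Second, a member of a packet over $F_i$ could have level tending to infinity, and so disappear in the limit. To exclude this, we write the doubling $\gamma$-factor of a supercuspidal representation as the integral of a matrix coefficient against $|D|^s$. Here $D$ is a class function that is regular on the whole family. A bound on the conductor then produces a class function of bounded level that pairs nontrivially with the representation.

### Outline

In §1 we compare orbits over close fields, and in §2 we compare representations of orthogonal groups. In §3 we compare multiplicities, which gives Theorem A.i). The bound on levels is in §4, and §5 completes the proofs. Appendix A constructs the compactification.

### Notation

Representations are smooth and complex, and parabolic induction is normalized. A quadratic form is written $Q$, and $B(x,y)=Q(x+y)-Q(x)-Q(y)$. It is *nondegenerate* if its projective quadric is smooth. The group scheme $\mathrm{SO}(V)$ is the reductive one, defined by the Dickson invariant in even rank [Con14, Appendix C]. In odd rank, "discriminant" means the signed half-discriminant. We write $v$ for normalized valuations and $\operatorname{sw}$ for Swan conductors. In $\gamma$-factors, $\psi$ has conductor the ring of integers.

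## 1. Orbits over close fields

This section proves that a variety with a suitable compactification has the same Hecke module over all sufficiently close fields. Aizenbud–Avni–Gourevitch [AAG12] proved a result of this type for their "uniform spherical pairs".

**1.1.** Let $F=F_\infty=\mathbb F_q((t))$ and $\varpi_\infty=t$. For $i\ge1$, let $\varpi_i=p^{1/i}$ and $F_i=W(\mathbb F_q)[1/p](\varpi_i)$. Let $S$ be the one-point compactification of the positive integers.

Teichmüller expansions in $\varpi_i$ identify $\mathbb E=\coprod_{i\in S}F_i$ with $F\times S$, and we give it the product topology. The field operations are continuous, because $\mathcal O_{F_i}/\varpi_i^i\cong\mathcal O_F/t^i$. This is the space of [LH24, §2].

Let $\mathcal A$ be the ring of germs at $\infty$ of continuous sections of $\mathbb E\to S$. It is a henselian local ring with residue field $F$ [LH24, 2.8]. It has no $\mathbb Z$-torsion, so identities between morphisms of smooth separated $\mathcal A$-schemes can be checked after inverting 2. An object of finite presentation over $\mathcal A$ has fibers over $F_i$ for all $i$ near $\infty$, which we denote by a subscript. We discard finitely many $i$ whenever convenient.

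**1.2.** For a quasiprojective $\mathcal A$-scheme $Z$ of finite presentation, the space $Z(\mathbb E)=\coprod_iZ(F_i)$ is locally compact, totally disconnected and metrizable (compare [LH24, 1.20]). It is compact if $Z$ is projective. We use the following facts.

a) Étale morphisms induce local homeomorphisms, since Newton's iteration converges uniformly in $i$. Hence smooth morphisms induce open maps, and they are locally projections.

b) A compact subset of $Z(\mathbb E)$ that misses $Z(F)$ also misses $Z(F_i)$ for $i\gg0$. Hence every $f\in C_c^\infty(Z(F))$ extends to $C_c^\infty(Z(\mathbb E))$, and its restrictions $f_i$ are well defined for $i\gg0$.

For a smooth group over $\mathcal A$, we use the Haar measures given by an invariant volume form. By a), we have $\int f_i=\int f$ and $(f*f')_i=f_i*f'_i$ for $i\gg0$.

**1.3.** Let a smooth affine $\mathcal A$-group $G$ act on an $\mathcal A$-scheme $X$. The following terminology is taken from [Bri07].

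**Definition.** A *log homogeneous compactification* of $X$ is an equivariant open embedding into a smooth projective scheme $\overline X$ such that

a) the complement is a relative normal crossings divisor $\sum_{j=1}^nD_j$, with each $D_j$ smooth and $G$-stable;

b) $\operatorname{Lie}G$ generates the bundle of vector fields tangent to all the $D_j$.

**1.4.** Assume that $X$ has such a compactification. Let $\mathbb K\subset G(\mathbb E)$ be a compact open subset whose fibers $K_i$ are subgroups, and write $K=K_\infty$.

**Proposition.** *For $i\gg0$ there are bijections $\beta_i:K\backslash X(F)\to K_i\backslash X(F_i)$ with the following properties.*

i) *For each $x\in X(\mathcal A)$, we have $\beta_i(Kx_\infty)=K_ix_i$ for $i\gg0$.*

ii) *For each $f\in\mathcal H(G(F),K)$ and $i\gg0$, the induced isomorphism $C_c^\infty(X(F))^K\to C_c^\infty(X(F_i))^{K_i}$ intertwines $f$ and $f_i$.*

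*Proof.* Let $T\to\overline X$ be the $\mathbb G_m^n$-torsor of bases of the line bundles $\mathcal O(-D_j)$. The inclusions $\mathcal O(-D_j)\subset\mathcal O$ define a $G$-invariant morphism $y:T\to\mathbb A^n$, with $y^{-1}(1,\dots,1)=X$. By 1.3.a), $y$ is smooth, and its relative tangent bundle is the pullback of the bundle in 1.3.b). Therefore
$$G\times T\to T\times_{\mathbb A^n}T,\qquad(g,x)\mapsto(gx,x)$$
is smooth.

Let $\mathbb Z^n$ act on $T(\mathbb E)$ through powers of $\varpi$. This action commutes with $G$. It has a compact open fundamental domain $\Omega$, since $\overline X(\mathbb E)$ is compact. Choose an ultrametric $d$ of diameter less than 1 on $\Omega$. Extend it invariantly to $T(\mathbb E)$, putting distinct translates at distance 1. We make three observations.

1. For compact $C\subset G(\mathbb E)$, the action $C\times_ST(\mathbb E)\to T(\mathbb E)$ is uniformly continuous. Indeed, it suffices to check this on the compact set $C\times_S\Omega$.

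2. There is $\epsilon>0$ such that, for every $i$, two points of $X(F_i)$ at distance less than $\epsilon$ lie in one $K_i$-orbit. Indeed, by 1.2.a), the image of $\mathbb K\times_ST(\mathbb E)$ is a neighborhood of the diagonal in $(T\times_{\mathbb A^n}T)(\mathbb E)$. Translate the two points into $\Omega$ and use compactness.

3. The Hausdorff distance between $X(F)$ and $X(F_i)$ tends to 0. Indeed, near each point of $\Omega\cap T(F)$ we can complete $y$ to étale coordinates. These identify a compact neighborhood with the product of a subset of some $F^k$ and a neighborhood of $\infty$. Changing the second coordinate from $\infty$ to $i$ moves points by an amount tending to 0, and it preserves each condition $y=\varpi^\lambda$ with $\lambda\in\mathbb Z^n$. Finitely many such neighborhoods suffice.

Choose $\epsilon_i\to0$ exceeding the distance in (3). Put $\beta_i(Kx)=K_ix'$ whenever $d(x,x')<\epsilon_i$.

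Suppose that $d(kx,x'')<\epsilon_i$ as well, with $k\in K$. By 1.2.a), $K_i$ tends to $K$ in the Hausdorff sense. So (1) gives $k'\in K_i$ with $d(k'x',x'')<\epsilon$, once $i$ exceeds a bound that is independent of $x$ and $k$. By (2), $K_ix'=K_ix''$. Thus $\beta_i$ is well defined, and the same argument constructs its inverse. By (2), we also have $\beta_i(Kx)=K_ix'$ whenever $d(x,x')<\epsilon$. This proves i).

For ii), write a double coset as $\coprod_jKg_j$, and lift the $g_j$ to $G(\mathcal A)$. By 1.2.b), the lifts decompose the corresponding double coset over $F_i$ for $i\gg0$. The associated operator is $\varphi\mapsto\sum_j\varphi(g_j\,\cdot)$. By (1), for $i\gg0$, the inequality $d(x,x')<\epsilon_i$ implies $d(g_{j,\infty}x,g_{j,i}x')<\epsilon$. ∎

## 2. Representations of orthogonal groups

Here we define convergence of representations as $i\to\infty$, and we check that it respects the usual operations. Versions of 2.4–2.8 appear in [Kaz86b, Gan15, Gan22]. We give proofs because we need all pure inner forms, with isomorphisms that are compatible with 1.4.

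**2.1.** Let $V\subset V'$ be nondegenerate quadratic spaces over $\mathcal A$, with $V$ a direct summand of the module $V'$. After inverting 2, extension by the identity on $V^\perp$ gives a homomorphism $\mathrm{SO}(V)\to\mathrm{SO}(V')$.

This homomorphism is defined over $\mathcal A$. Indeed, $\mathrm{SO}(V)$ is the even Clifford group modulo $\mathbb G_m$, so it acts on the Clifford algebra of $V'$ by conjugation. It preserves $V'$ and acts trivially on $V'/V$, as one checks after inverting 2.

Let $W\subset V$ be a nondegenerate hyperplane, and let $X$ be the scheme of isometric linear maps $W\to V$. For every $i\in S$, restriction to $W$ is a bijection
$$\mathrm{SO}(V)(F_i)\xrightarrow{\sim}X(F_i).$$
Indeed, $\mathrm O(V)(F_i)$ is transitive by Witt's theorem [EKM08, Theorem 8.3]. The stabilizer is generated by the reflection in $W^\perp$, and it maps isomorphically to $\mathrm O(V)(F_i)/\mathrm{SO}(V)(F_i)$. In characteristic 2 and odd dimension, both of these groups are trivial.

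By Theorem A.3, $X$ has a log homogeneous compactification for $\mathrm{SO}(V)\times\mathrm{SO}(W)$.

**2.2.** Quadratic spaces and Gross–Prasad data over $F$ lift to $\mathcal A$, and so do torsors under smooth groups. Isotropic vectors also lift. So we can write $V=\mathbb H^l\oplus V_{\rm an}$, with $V_{\rm an}$ anisotropic over $F$. By 1.2.b), $V_{\rm an}$ is anisotropic over $F_i$ for $i\gg0$.

The pure inner forms of $V_\infty$ and of $V_i$ then correspond bijectively for $i\gg0$. Indeed, over any nonarchimedean local field there is one form if $\dim V\le1$ or $V=\mathbb H$, and there are two otherwise. The two forms either have different Witt indices, or have binary anisotropic kernels whose difference is anisotropic. Both conditions persist over $F_i$.

**2.3.** Let $G=\mathrm{SO}(V)$. For $c\in\mathbb R^l$, define a norm on $V_i$ by
$$\alpha_c\Big(x+\sum_j(a_je_j+b_jf_j)\Big)=\min\big(\tfrac12v(Q(x)),\ v(a_j)+c_j,\ v(b_j)-c_j\big),\qquad x\in V_{{\rm an},i}.$$
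These norms form the apartment of the diagonal split torus in the building of $G(F_i)$, in every residue characteristic [BT87, §2].

Let $J_i$ be the stabilizer of $\alpha_0$. For $m\ge1$, put
$$K_i^m=\{g\in J_i\mid\alpha_0(gx-x)\ge\alpha_0(x)+m\text{ for all }x\}.$$
By compactness of projective space, $\alpha_0$ is locally constant on the nonzero vectors of $V(\mathbb E)$, and it differs from the sup norm by a bounded amount. Hence the $J_i$, and their normal subgroups $K_i^m$, are the fibers of compact open subsets of $G(\mathbb E)$.

From now on, parabolic and Levi subgroups contain the diagonal torus. We need two properties.

a) $K^m_i$ has an Iwahori factorization for each parabolic. Its Levi part is a product of groups $1+\varpi_i^mM_k(\mathcal O_{F_i})$ and the group $K_i^m$ of a smaller orthogonal group. This follows from the factorization in $\mathrm{GL}(V)$ and [CGP15, Proposition 2.1.8].

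b) $J_i$ contains an Iwahori subgroup, the group $\mathrm{SO}(V_{\rm an})(F_i)$, and representatives of the Weyl group. So the affine Bruhat decomposition gives $G(F_i)=\bigcup_\lambda J_i\lambda(\varpi_i)J_i$, with $\lambda$ dominant.

**2.4.** Write $\mathcal H_i^m=\mathcal H(G(F_i),K_i^m)$.

**Proposition.** *For each $m$ and $i\gg0$, there are algebra isomorphisms $\kappa_i:\mathcal H^m_\infty\to\mathcal H^m_i$ such that each $f$ satisfies $\kappa_i(f)=f_i$ for $i\gg0$. They commute with complex conjugation, with inversion on $G$, and with evaluation at $1$.*

*Proof.* We may assume $\dim V\ge2$. Let $\Sigma$ consist of the indicator functions of the $K^m_\infty$-cosets in $J_\infty$, and of the double cosets of $\lambda(t)$, where $\lambda$ runs over finitely many generators of the dominant monoid. By 2.3, the set $\Sigma$ generates $\mathcal H_\infty^m$, and its extension $\Sigma_i$ generates $\mathcal H^m_i$ for $i\gg0$.

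Choose $W\subset V$ as in 2.1. Apply 1.4 to $X$ and the groups $K_i^m\times(K_i^m\cap\mathrm{SO}(W))$. Under $X(F_i)=G(F_i)$, the resulting isomorphism sends $1_{K_\infty^m}$ to $1_{K^m_i}$, and it intertwines left convolution by $\Sigma$ and by $\Sigma_i$. It therefore restricts to a linear bijection $\mathcal H^m_\infty\to\mathcal H_i^m$ that sends each word in $\Sigma$ to the same word in $\Sigma_i$. This is $\kappa_i$.

It preserves evaluation at 1, because it comes from a bijection of orbits. The other assertions can be checked on $\Sigma$, using 1.2. ∎

Kazhdan's isomorphisms for $\mathrm{GL}_k$ [Kaz86b] have the same properties. So for the rest of this section, $G$ may be a product of special orthogonal and general linear groups. By finite generation, the $\kappa_i$ for two given values of $m$ are compatible when $i\gg0$.

**2.5.** Let $\pi_i$ and $\pi$ be representations of $G(F_i)$ and $G(F)$.

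**Definition.** We write $\pi_i\to\pi$ if, for each $m$ and $i\gg0$, the modules $\pi_i^{K_i^m}$ and $\pi^{K^m_\infty}$ are isomorphic through $\kappa_i$.

For admissible representations, this is compatible with contragredients.

**Lemma.**

i) *If $\pi$ is irreducible, there are irreducible $\pi_i\to\pi$. They are unique for $i\gg0$, and they determine $\pi$.*

ii) *If moreover $\pi$ is tempered or supercuspidal, then so is $\pi_i$ for $i\gg0$.*

iii) *Let $G=\mathrm{SO}(V)$ with $V\ne\mathbb H$, and fix $m$. Any sequence of irreducible supercuspidal $\pi_i$ with $\pi_i^{K_i^m}\ne0$ has a subsequence that converges to an irreducible representation.*

*Proof.* Part i) follows from the bijection between simple Hecke modules and irreducible representations with fixed vectors.

Temperedness is detected by the reduced $C^*$-completion of the Hecke algebra. This depends only on the involution and the trace $f\mapsto f(1)$, which $\kappa_i$ preserves. When the center is compact, supercuspidality means that the Hecke module embeds in the Hecke algebra, so it too is preserved, in both directions. For $\mathrm{GL}_k$, see [Gan15]. This proves ii).

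Part iii) follows, because $G(F)$ has finitely many supercuspidal representations of each level [Ber84]. ∎

**2.6.** Let $P=MN$ be a parabolic subgroup. When $M=\mathrm{GL}_k\times\mathrm{SO}(V')$, write $\rho_s=\rho\otimes|\det|^s$.

**Lemma.** *Let $\rho_i\to\rho$ be admissible representations of $M$. Then $\operatorname{Ind}_P\rho_i\to\operatorname{Ind}_P\rho$. For the twists $\rho_s$, the isomorphisms on fixed vectors and the bound on $i$ can be taken independent of $s$. These isomorphisms respect evaluation at $1$. If $\rho$ and the $\rho_i$ are trivial, they respect evaluation at any given $g\in G(\mathcal A)$ for $i\gg0$.*

*Proof.* Fix $m$, and choose $g_1=1,g_2,\dots,g_a\in G(\mathcal A)$ representing $P(F)\backslash G(F)/K_\infty^m$. Since $P\backslash G$ is projective, they also represent the double cosets over $F_i$ for $i\gg0$. Evaluation at the $g_j$ gives
$$(\operatorname{Ind}_P\rho_i)^{K_i^m}=\bigoplus_j\rho_i^{K_{j,i}},$$
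where $K_{j,i}$ is the projection to $M$ of $P\cap g_jK_i^mg_j^{-1}$. These groups are the fibers of compact open subsets of $M(\mathbb E)$.

A generator of the Hecke algebra acts as a finite sum of right translations by elements $h\in G(\mathcal A)$. Write $g_jh=bg_{j'}k$, with $b\in P(\mathcal A)$ and $k_i\in K_i^m$. The matrix of the generator is built from the finitely many Hecke operators of $M$ attached to these $b$. The modulus character and $|\det|^s$ are eventually constant on each $b$, uniformly in $s$. So the matrices over $F$ and $F_i$ agree for $i\gg0$. Writing $g=bg_jk$ proves the last assertion. ∎

**2.7.** Call a sequence $\pi_i$ of finite length representations *bounded* if there is an $m$ such that every irreducible subquotient of $\pi_i$ has a cuspidal support $(M,\rho)$ with $\rho^{K^m_i\cap M}\ne0$. Contragredients and parabolic induction preserve this property.

A convergent sequence of irreducible representations is bounded. Indeed, if $\pi\subset\operatorname{Ind}\rho$ with $\rho$ supercuspidal, then $\pi_i$ is a subquotient of $\operatorname{Ind}\rho_i$ by 2.6, and $\rho_i$ is supercuspidal by 2.5.

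**Lemma.** *Let $\pi_i$ be bounded, with $m$ as above.*

i) *Every irreducible representation in a Bernstein component that meets $\pi_i$ has $K_i^m$-fixed vectors. For every representation $R$, we have $\operatorname{Hom}_G(R,\pi_i)=\operatorname{Hom}_{\mathcal H_i^m}(R^{K_i^m},\pi_i^{K_i^m})$.*

ii) *If $\pi_i\to\pi$ with $\pi$ of finite length, and $R_i\to R$, then $\operatorname{Hom}(R_i,\pi_i)\cong\operatorname{Hom}(R,\pi)$ for $i\gg0$.*

*Proof.* An irreducible representation in the component of $(M,\rho)$ has a Jacquet module that contains an unramified twist of a Weyl conjugate of $\rho$. By 2.3 and Jacquet's lemma, it has $K^m_i$-fixed vectors. So on these components, taking fixed vectors is an equivalence with the modules over a direct factor of $\mathcal H_i^m$ [Ber84]. This gives i). Part ii) follows after enlarging $m$ so that it also works for $\pi$. ∎

**2.8.** Let $M=\mathrm{GL}_k\times\mathrm{SO}(V')\subset\mathrm{SO}(V)$, and let $\rho_i\to\rho$ be irreducible. Write $\mathcal J(s):\operatorname{Ind}_P\rho_s\to\operatorname{Ind}_{\bar P}\rho_s$ for the operator given by integration over $\bar N$. Its composite with the operator in the other direction is the scalar $\mu(s,\rho)^{-1}$.

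**Lemma.** *For each large $m$ and $i\gg0$, the isomorphisms of 2.6 identify $\mathcal J_i(s)$ with $\mathcal J(s)$ on fixed vectors. Hence $\mu(s,\rho_i)=\mu(s,\rho)$ for $i\gg0$.*

*Proof.* For generic $s$, the space of intertwining operators over $F$ is a line, by the geometric lemma. By 2.7.i), the same is true for the Hecke modules. So the two operators are proportional.

Take $0\ne w\in\rho^{K^m\cap M}$, and let $f$ be the fixed vector supported on $PK^m$ with $f(1)=w$. Over both fields, $(\mathcal J(s)f)(1)=\operatorname{vol}(K^m\cap\bar N)\,w$. The volumes agree for $i\gg0$. ∎

## 3. Multiplicities

We now show that Bessel multiplicities are eventually constant along convergent sequences. Codimension one follows from §1. We reduce the general case to it as in [GGP12, §15], with the linear algebra rearranged so that it is valid in characteristic 2.

**3.1.** Let $W\subset V$ be a nondegenerate hyperplane over $\mathcal A$.

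**Proposition.** *Let $\pi_i\to\pi$ and $\sigma_i\to\sigma$ be bounded sequences for $\mathrm{SO}(V)$ and $\mathrm{SO}(W)$, with limits of finite length. For $i\gg0$,*
$$\operatorname{Hom}_{\mathrm{SO}(W_i)}(\pi_i\otimes\sigma_i,\mathbb C)\cong\operatorname{Hom}_{\mathrm{SO}(W_\infty)}(\pi\otimes\sigma,\mathbb C).$$

*Proof.* By 2.1 and Frobenius reciprocity, the left side is the space of equivariant maps $C_c^\infty(X(F_i))\to(\pi_i\boxtimes\sigma_i)^\vee$. The same holds over $F$. Applying 1.4 to finitely many generators of each Hecke algebra shows that $C_c^\infty(X(F_i))\to C_c^\infty(X(F))$ in the sense of 2.5. Now use 2.7.ii). ∎

**3.2.** Fix a Gross–Prasad datum over $\mathcal A$ with $r\ge1$. Put
$$V^+=V\oplus\mathcal Ae,\qquad Q(x+ae)=Q(x)+a\,\xi(x).$$
The subspace $Y=\langle e_1,\dots,e_r,e\rangle$ is isotropic, and $Y^\perp/Y\cong W$. So $V^+\cong W\oplus\mathbb H^{r+1}$ is nondegenerate. The stabilizer $P$ of $Y$ has Levi factor $\mathrm{GL}_{r+1}\times\mathrm{SO}(W)$.

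**Lemma.** *Work over any $F_i$, including $F$. Let $\pi$ and $\sigma$ be irreducible, and let $\tau$ be an irreducible supercuspidal representation of $\mathrm{GL}_{r+1}$. For all $s$ outside a countable set,*
$$m(\pi,\sigma)=\dim\operatorname{Hom}_{\mathrm{SO}(V)}\big(\operatorname{Ind}_P(\tau_s\boxtimes\sigma)\otimes\pi,\mathbb C\big).$$

*Proof.* Identify $P\backslash\mathrm{SO}(V^+)$ with the set of translates $Y'$ of $Y$. We first show that those with $Y'\not\subset V$ form one $\mathrm{SO}(V)$-orbit.

By Witt's theorem, we may assume that $Y'=\langle e_1,\dots,e_r,e+x\rangle$, where $0\neq x\in V_0$ and $Q(x)+\xi(x)=0$.

- If $Q(x)\ne0$, the reflection in $x$ sends $e$ to $e+x$. If $W=0$, this would put $Y'$ in the other family of maximal isotropic subspaces. So $W\ne0$, and we can precompose with the reflection in an anisotropic vector of $W$, which fixes $e$.
- If $Q(x)=0$, then $x\in W$, and $B(x,W)\ne0$ by nondegeneracy. Choose $u\in V_0$ with $\xi(u)=1$ and $B(u,x)=0$. The element $1+xu$ of the even Clifford group sends $e$ to $e+x$.

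In both cases the transformation comes from $\mathrm{SO}(V_0)$ as in 2.1.

Next we compute the stabilizer. An element of $\mathrm{SO}(V_0)$ that fixes $e$ preserves $W$, and it acts on $Y^\perp/Y\cong W$ through $\mathrm{SO}(W)$. By 2.1, it lies in $\mathrm{SO}(W)$. So the stabilizer of $Y$ is $(\mathrm{GL}_r\times\mathrm{SO}(W))N_r$, where $N_r$ is the unipotent radical of the stabilizer of $\langle e_1,\dots,e_r\rangle$.

For $u\in N_r$, we have $ue=e+\sum_j\xi(u^{-1}f_j)e_j$. Hence the stabilizer maps onto the product of $\mathrm{SO}(W)$ with the mirabolic subgroup of $\mathrm{GL}_{r+1}$. The restriction of $\tau$ to the mirabolic subgroup is compactly induced from a nondegenerate character [BZ76], and we can choose that character to pull back to $\nu^{-1}$. So the sections supported on the open orbit form
$$\operatorname{cInd}_{U\rtimes\mathrm{SO}(W)}^{\mathrm{SO}(V)}(\sigma\otimes\nu^{-1}).$$
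The space of maps from this representation to $\pi^\vee$ has dimension $m(\pi,\sigma)$.

The subspaces $Y'\subset V$ form at most two orbits, and these are flag varieties of $\mathrm{SO}(V)$. The sections over each are parabolically induced from the product of $\tau_{s+s_0}$, for a fixed $s_0$, and a representation of a smaller orthogonal group. The possible cuspidal supports form a closed subset of the Bernstein variety. For all but countably many $s$, it does not contain the cuspidal support of $\pi^\vee$. Then some element of the Bernstein center kills these sections and acts by 1 on $\pi^\vee$. So they contribute neither to $\operatorname{Hom}$ nor to $\operatorname{Ext}^1$. ∎

**3.3.** Now let $r\geq 0$ be arbitrary.

**Theorem.** *If $\pi_i\to\pi$ and $\sigma_i\to\sigma$ are irreducible, then $m(\pi_i,\sigma_i)=m(\pi,\sigma)$ for $i\gg0$.*

*Proof.* For $r=0$, this is 3.1. Otherwise choose supercuspidal $\tau_i\to\tau$, and choose one $s$ for which 3.2 holds over every $F_i$. Apply 3.1 to $V\subset V^+$, using 2.6 and 2.7. ∎

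Theorem A.i) follows, because $m(\pi_i,\sigma_i)\le1$ in characteristic 0 [Wal12a; GGP12, §15].

## 4. Conductors and levels

After recalling the $p$-adic results that we need, we prove that supercuspidal representations of bounded Swan conductor have bounded level, uniformly in $i$. The argument is related to the proof of stability of doubling $\gamma$-factors by Rallis–Soudry [RS05].

**4.1.** For a parameter $\phi$, write $\phi^{\rm ss}(w)=\phi(w,\operatorname{diag}(|w|^{1/2},|w|^{-1/2}))$. The following statements hold over every $p$-adic field.

(P1) There is a bijection $(*)$. It matches tempered representations with tempered parameters, and it is compatible with the Langlands classification.

(P2) If $\pi$ is an irreducible subquotient of $\operatorname{Ind}(\tau\boxtimes\sigma)$, then $\phi_\pi^{\rm ss}=\phi_\tau^{\rm ss}\oplus\phi_\sigma^{\rm ss}\oplus(\phi_\tau^{\rm ss})^\vee$.

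(P3) For fixed $V$ and $\tau$, the ratio $\mu(s,\tau\boxtimes\pi)/\Gamma(s,\phi_\tau\otimes\phi_\pi)$ is independent of $\pi$. The trivial representation has $\phi^{\rm ss}=\lambda_V$.

(P4) The doubling $\gamma$-factor of $\pi$ [LR05] equals $\gamma(s,\phi_\pi,\psi)$.

(P5) The statement of Theorem A.ii) holds.

For (P1)–(P4), see [Art13, MR18, Ish23], [CZ21, Theorem 4.4 and Appendix A] and [Pen25, §2]. For (P5), see [Wal12b, MW12]; the formulation up to $\mathrm O(V)$-conjugacy is explained in [AG17, §5].

**4.2.** For the rest of this section, let $V\ne\mathbb H$ have rank $n\ge2$ over $\mathcal A$, and let $G=\mathrm{SO}(V)$. The usual doubled space $V\oplus(-V)$ is degenerate when $p=2$ and $n$ is odd. We use instead the split space
$$V^\square=V\oplus V^*,\qquad Q(x+\ell)=Q(x)+\ell(x).$$
Put $G^\square=\mathrm{SO}(V^\square)$. The orthogonal complement of $V$ is $V^-=\{-x+B(x,\cdot)\}$, which is a copy of $-V$. After inverting 2, we have $V^\square=V\oplus V^-$, and the Lagrangian $L=V^*$ is the diagonal. By 2.1, $G\times G$ acts on $V^\square$ over $\mathcal A$. We identify $G$ with the first factor.

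The involution $\iota$ that equals $-1$ on $V$ and $1$ on $V^-$ sends $\ell$ to $\ell-2B^{-1}\ell$. It is defined over $\mathcal A$, because $\det B$ is a unit or twice a unit.

Choose a Lagrangian $L'$ complementary to $L$, and let $P$ and $\bar P$ be the stabilizers of $L$ and $L'$. In characteristic 0, both $L'$ and $\iota L$ are transverse to $L$, so they lie in the same family. As $\mathcal A$ is local, there is $w\in G^\square(\mathcal A)$ with $w\iota L=L'$. Define
$$D(g)=\det\big(L\xrightarrow{\,wg\,}V^\square\to V^\square/L'=L\big).$$
This is a regular function on $G$ over $\mathcal A$. It is a class function, because the diagonal copy of $G$ preserves $L$ and $\iota L$ and has determinant 1 on each.

**4.3.** Fix $i<\infty$. Let $\sigma$ be an irreducible supercuspidal representation of $G(F_i)$, and let $\varphi$ be a matrix coefficient of $\sigma$. Let $f\in\operatorname{Ind}_P|\det|^s$.

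Up to a factor $ab^s$, the function $g\mapsto(\mathcal J(s)f)(wg)$ is the image of $f$ under the doubling intertwining operator, evaluated at $\iota g$. So the functional equation of [LR05], together with (P4), reads
$$\int_G(\mathcal J(s)f)(wg)\,\varphi(g)\,dg=\gamma^\square(s,\sigma)\int_Gf(g)\,\varphi(g)\,dg,\tag{1}$$
where $\gamma^\square(s,\sigma)=\pm c_i(s)\,\gamma(s+\tfrac12,\phi_\sigma,\psi)$. Here $c_i$ is a nonzero rational function of $q^{-s}$ that does not depend on $\sigma$. We will not need its value.

Write $\operatorname{ord}$ for the order of vanishing at $q^{-s}=0$. The definition of $\gamma$-factors gives
$$\operatorname{ord}\gamma^\square(s,\sigma)=\operatorname{ord}c_i+\dim\phi_\sigma+\operatorname{sw}\phi_\sigma.\tag{2}$$

**Lemma.** *Let $j=\operatorname{ord}\gamma^\square(s,\sigma)$. If $\varphi(1)\ne0$, then $\int_{v(D(g))=j}\varphi(g)\,dg\ne0$.*

*Proof.* For $x\in G^\square$, let $\Delta(x)$ be the determinant of $x^{-1}:L\to V^\square/L'$. Then $\Delta(b\bar n)=\det(b|_L)^{-1}$ for $b\in P$ and $\bar n\in\bar N$. The modulus character of $P$ is $|\det|^{n-1}$. So for $\operatorname{Re}s\gg0$,
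$$(\mathcal J(s)f)(h)=\int_{P\backslash G^\square}f(x)\,|\Delta(xh^{-1})|^{s-(n-1)/2}\,dx.$$
The image of $G$ in $P\backslash G^\square$ is open, with complement of measure zero. Taking $h=wg'$, we get a constant $C>0$ with
$$(\mathcal J(s)f)(wg')=C\int_Gf(g)\,|D(g'g^{-1})|^{s-(n-1)/2}\,dg.$$
Choose $f$ so that $f|_G$ is the indicator function of a small compact open subgroup. Then (1) becomes
$$\gamma^\square(s,\sigma)\,\varphi(1)=C\int_G|D(g)|^{s-(n-1)/2}\varphi(g)\,dg.$$
Now compare the coefficients of $q^{-js}$. ∎

**4.4.** We control $c_i$ by testing it on one representation that comes from $F$.

**Lemma.** *The integers $\operatorname{ord}c_i$ are bounded above.*

*Proof.* Choose an irreducible supercuspidal representation $\sigma$ of $G(F)$. One exists in depth zero [MP96], since finite reductive groups have cuspidal representations. Let $\sigma_i\to\sigma$.

For large $m$, consider the matrix coefficient $\varphi(g)=\operatorname{tr}(\sigma(g)e_{K^m})$, where $e_{K^m}$ is the projector onto fixed vectors. It is the unique element of $\mathcal H^m_\infty$ with $\int\varphi h=\operatorname{tr}\sigma(h)$ for all $h\in\mathcal H_\infty^m$. So by 2.4, $\varphi_i$ is a matrix coefficient of $\sigma_i$ for $i\gg0$.

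The map $G(F)\to(P\backslash G^\square)(F)$ is injective. Indeed, if $gL=L$, then $(g-1)L\subset L\cap V=0$. Since $g$ also fixes $V^-$, it fixes $V\subset L+V^-$. The support of $\varphi$ is compact, so there is a family $f$ of fixed level for which $\int_Gf\varphi$ is not identically zero in $s$.

Both integrals in (1) are finite linear combinations of values of $f$ and $\mathcal J(s)f$. By 2.6 and 2.8, they are independent of $i$ for $i\gg0$. So $\gamma^\square(s,\sigma_i)$ is independent of $i$ as well, and (2) gives the bound. ∎

**4.5.** We can now bound the level.

**Theorem.** *Let $\sigma_i$ be irreducible supercuspidal representations of $G(F_i)$, for infinitely many $i$, with $\operatorname{sw}\phi_{\sigma_i}$ bounded. Then there is an $m$ such that $\sigma_i^{K_i^m}\ne0$ for $i\gg0$.*

*Proof.* By (2) and 4.4, the integers $j_i=\operatorname{ord}\gamma^\square(s,\sigma_i)$ are at most some $j_0$. Let $\Phi_i$ be the indicator function of $\{v(D)=j_i\}$. It is a locally constant class function.

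Consider the Euler–Poincaré function of $\sigma_i$ [SS97, III.4]. It is a linear combination of functions
$$\epsilon_{\mathfrak f}\cdot\overline{\operatorname{tr}(\,\cdot\mid\sigma_i^{U_{\mathfrak f}})},$$
each supported on the stabilizer $G_{\mathfrak f}$ of a facet $\mathfrak f$. Here $\epsilon_{\mathfrak f}$ is the orientation character, and $U_{\mathfrak f}$ is an open normal subgroup of $G_{\mathfrak f}$.

Since $\sigma_i$ is projective, this function has trace 1 on $\sigma_i$ and trace 0 on every other irreducible representation. The same is true of a multiple of $\bar\varphi$, where $\varphi$ is a matrix coefficient with $\varphi(1)\ne0$. By Kazhdan's density theorem [Kaz86a], invariant distributions agree on the two functions. So Lemma 4.3 gives a facet $\mathfrak f$ with
$$\int_{G_{\mathfrak f}}\Phi_i(g)\,\epsilon_{\mathfrak f}(g)\operatorname{tr}(g\mid\sigma_i^{U_{\mathfrak f}})\,dg\ne0.\tag{3}$$

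After conjugation, the barycenter of $\mathfrak f$ is a norm $\alpha_c$ with all $|c_k|\le1$. Then $G_{\mathfrak f}$ lies in a compact set $\mathcal C\subset G(\mathbb E)$ that is independent of $i$. The facet itself lies in the region $|c_k|\le2$, which $K^m_i$ fixes pointwise for $m\ge5$.

Since $D$ is continuous on $G(\mathbb E)$, there is an $m\ge5$ such that $v(D(gk)-D(g))>j_0$ for all $i$, all $g\in\mathcal C\cap G(F_i)$ and all $k\in K_i^m$. Then $\Phi_i\epsilon_{\mathfrak f}$ is right $K_i^m$-invariant on $G_{\mathfrak f}$. So (3) forces $\sigma_i^{K_i^m}\ne0$. ∎

## 5. Parameters and root numbers

It remains to show that $(\phi_{\pi_i},\eta_{\pi_i})$ stabilizes along a convergent sequence. Plancherel measures control the parameter, and the multiplicities of §3 control the character. Theorem 4.5 then shows that every pair occurs.

**5.1.** Fix Deligne's isomorphisms between the quotients of $W_F$ and $W_{F_i}$ by their $i$-th ramification subgroups [Del84]. Each parameter $\phi$ over $F$ gives parameters $\phi_i$ over $F_i$ for $i\gg0$, with the same component group. We use the following facts.

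a) For $i\gg0$, this preserves $L$-factors, conductors and symplectic root numbers, and it is compatible with class field theory [Del84, 3.6–3.7]. So it preserves $\Gamma$, genericity and $\chi$.

b) Any sequence of parameters over the $F_i$ with bounded Swan conductors comes, for $i\gg0$, from a sequence of parameters over $F$.

c) If $\tau_i\to\tau$ are irreducible representations of $\mathrm{GL}_k$, then $\phi_{\tau_i}=(\phi_\tau)_i$ for $i\gg0$ [Gan15, ABPS16].

d) For $V$ over $\mathcal A$, we have $\lambda_{V_i}=(\lambda_{V_\infty})_i$ for $i\gg0$. This is [LH24, Proposition 2.8], applied to the discriminant algebra.

**5.2.** Let $\pi_i\to\pi$ be irreducible representations of $\mathrm{SO}(V)$, with $\pi$ tempered. By 2.5 and (P1), $\phi_{\pi_i}$ is tempered for $i\gg0$.

**Proposition.** *There is a unique tempered parameter $\phi_\pi$ that satisfies the identity in Theorem B. We have $\phi_{\pi_i}=(\phi_\pi)_i$ for $i\gg0$.*

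*Proof.* Let $\tau$ be supercuspidal, with parameter $\rho$. By 2.8, (P3) and 5.1, for $i\gg0$ we have
$$\Gamma(s,\rho_i\otimes\phi_{\pi_i})=\Gamma(s,\rho\otimes\lambda_V)\,\frac{\mu(s,\tau\boxtimes\pi)}{\mu(s,\tau\boxtimes\mathbf 1)}.\tag{4}$$
For any $\phi$, the function $\Gamma(s,\phi)$ tends to $q^{\dim\phi+\operatorname{sw}\phi}$ as $s\to+\infty$. Taking $\rho$ trivial in (4), we see that $\operatorname{sw}\phi_{\pi_i}$ is eventually constant. So $\phi_{\pi_i}$ comes from a tempered parameter $\phi^{(i)}$ over $F$.

A tempered parameter $\phi$ is determined by the functions $\Gamma(s,\rho\otimes\phi)$, as in [GS12]. To see this, let $\rho$ be unitary, and let $n_b$ be the multiplicity in $\phi$ of $\rho^\vee$ tensored with the $b$-dimensional representation of $\mathrm{SL}_2$. The function vanishes to order $n_{b+2}-n_b$ at $s=(b+1)/2$. This determines all the $n_b$, by descending induction.

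Up to unramified twist, $W_F$ has finitely many irreducible representations of bounded dimension and conductor. Twisting only translates $s$. So finitely many instances of (4) determine $\phi^{(i)}$, which is therefore eventually constant. Its value is $\phi_\pi$. ∎

**5.3.** If $V$ has even rank, lift $\delta$ to $\mathcal A^\times$, and use the lift to normalize $(*)$ over each $F_i$.

**Proposition.** *The characters $\eta_{\pi_i}$ of $A_{\phi_\pi}$ are eventually equal to a character $\eta_\pi$ that depends only on $\pi$ and $\delta$.*

*Proof.* Embed $V$ as a hyperplane in a nondegenerate space $V^+$ over $\mathcal A$. If $V$ has even rank, choose $V^+$ with discriminant $\delta$.

The unitary induction of $\pi$ to $\mathrm{SO}(V^+)(F)$ is a direct integral of irreducible tempered representations. The inclusion of $\operatorname{cInd}\pi$ into it is defined pointwise almost everywhere [Ber88]. So $\operatorname{cInd}\pi$ has an irreducible tempered quotient. By Frobenius reciprocity, there is a tempered $\pi^+$ with $m(\pi^+,\pi)\ne0$.

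By 3.3, $m(\pi_i^+,\pi_i)\ne0$ for $i\gg0$. By (P5), $\eta_{\pi_i}$ is then the restriction of the character $\chi$ attached to $\phi_{\pi_i^+}$ and $\phi_{\pi_i}$. By 5.2 and 5.1.a), this is the restriction of the character $\chi$ attached to $\phi_{\pi^+}$ and $\phi_\pi$. The latter is defined over $F$, without reference to any lifts. ∎

**5.4.** We can now prove Theorem B. Agreement over close fields means the following: whenever $\pi_i\to\pi$ are irreducible,
$$(\phi_{\pi_i},\eta_{\pi_i})=((\phi_\pi)_i,\eta_\pi)\quad\text{for }i\gg0.\tag{5}$$

*Proof of Theorem B.* For tempered $\pi$, use 5.2 and 5.3. In general, $\pi$ is the Langlands quotient of a standard module $\operatorname{Ind}\rho$. We define $(\phi_\pi,\eta_\pi)$ from $\rho$ by the usual recipe. If $\rho_i\to\rho$, then $\operatorname{Ind}\rho_i$ is a standard module by 2.5, and $\pi_i$ is a quotient of it by 2.6 and 2.7. So (P1) and 5.1.c) give (5).

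For injectivity, suppose that $\pi$ and $\pi'$ have the same image. By (5), $\pi_i=\pi_i'$ in $\Pi(V_i)$ for $i\gg0$. By 2.2, $\pi$ and $\pi'$ live on the same pure inner form. In even rank, the outer conjugation is realized by a reflection over $\mathcal A$ that preserves $\alpha_0$, so it respects convergence. Hence $\pi=\pi'$ in $\Pi(V_\infty)$, by 2.5.i).

For surjectivity, fix $(\phi,\eta)$, and let $\pi_i$ correspond to $(\phi_i,\eta)$. By 2.2, after passing to a subsequence, the $\pi_i$ live on the fibers of one pure inner form over $\mathcal A$. We may also assume that their cuspidal supports
$$\rho_i=\tau_{1,i}\boxtimes\dots\boxtimes\tau_{a,i}\boxtimes\sigma_i$$
live on one Levi subgroup, where we regard $\mathrm{SO}(\mathbb H)$ as $\mathrm{GL}_1$.

By (P2), the parameter of $\tau_{j,i}$ is a constituent of $\phi_i^{\rm ss}$. So by 5.1.c), the $\tau_{j,i}$ converge along a subsequence. Again by (P2), $\operatorname{sw}\phi_{\sigma_i}$ is bounded. So by 4.5 and 2.5.iii), the $\sigma_i$ converge along a subsequence. Thus $\operatorname{Ind}\rho_i\to\operatorname{Ind}\rho$ for an irreducible $\rho$.

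By 2.7.i), $\pi_i^{K_i^m}\ne0$ for a fixed $m$. This module is one of the finitely many simple subquotients of $(\operatorname{Ind}\rho)^{K^m_\infty}$. So along a further subsequence, $\pi_i$ converges to an irreducible $\pi$. By (5), its image is $(\phi,\eta)$. ∎

**5.5.** Finally, we prove the dichotomy.

*Proof of Theorem A.ii).* Lift the datum to $\mathcal A$, and let $\delta$ be the discriminant of its member of odd rank. By 2.2, its twists over $F$ correspond to its twists over $F_i$ for $i\gg0$.

By Theorem B, only finitely many pairs $(\pi,\sigma)$ have the given parameters. For $i\gg0$, the map $(\pi,\sigma)\mapsto(\pi_i,\sigma_i)$ is a bijection onto the corresponding packet over $F_i$, and it preserves the characters $\eta$. By 3.3, it preserves multiplicities. By 5.1.a), the parameters over $F_i$ are generic and have the same character $\chi$. The result now follows from (P5). ∎

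## Appendix A. Compactifying the Gross–Prasad variety

We construct the compactification used in 2.1, by embedding $X$ in an orthogonal Grassmannian and blowing up rank loci. The method follows the construction of complete collineations [Vai84, Kau00]. The point is to verify log homogeneity without dividing by 2.

**A.1.** Let $a\in\{b,b+1\}$, and let $M_{a,b}$ be the scheme of $a\times b$ matrices $z$ over $\mathbb Z$. Write $\lambda$ for the first row of $z$, and $A$ for the remaining rows. Let $H_{a,b}$ be the group generated by column operations, by row operations on $A$, and by additions of rows of $A$ to $\lambda$. It preserves the determinantal subschemes
$$C_1\subset\dots\subset C_{a+b-1},\qquad C_{2j+1}=\{\operatorname{rk}z\le j\},\quad C_{2j+2}=\{\operatorname{rk}A\le j\}.$$
Blow up $C_1$, then the strict transform of $C_2$, and so on. Call the result $\widetilde M_{a,b}$.

**Lemma.** *The scheme $\widetilde M_{a,b}$ is smooth, and its exceptional divisors satisfy 1.3.a) and 1.3.b) for $H_{a,b}$.*

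*Proof.* We use induction on $a+b$. The case $b=0$ is trivial.

On the blowup of the origin, consider the chart where the entry $x=z_{11}$ generates the ideal of all entries. Its translates cover every geometric fiber, because any nonzero matrix can be moved to one with $z_{11}\ne0$. On this chart, we can write uniquely
$$z=x\begin{pmatrix}1\ \ 0\ \cdots\ 0\\ {}^tz'\end{pmatrix}u,$$
where $z'\in M_{b,a-1}$, and $u$ adds multiples of the first column to the others. So the chart is $\mathbb A^1\times\mathbb A^{b-1}\times M_{b,a-1}$.

Expanding minors shows that the strict transform of $C_{j+1}$ is the pullback of the subscheme $C_j$ of $M_{b,a-1}$. Hence the preimage of the chart in $\widetilde M_{a,b}$ is $\mathbb A^1\times\mathbb A^{b-1}\times\widetilde M_{b,a-1}$.

Scalars give the vector field $x\,\partial_x$, and the elements $u$ act transitively on the second factor. Along $u=1$, the action of $H_{b,a-1}$ on $z'$ is induced by elements of $H_{a,b}$. So the induction hypothesis applies. ∎

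**A.2.** Let $L_1$ and $L_2$ be free $\mathbb Z$-modules of ranks $a-1$ and $b$. Form the split spaces
$$V_1=L_1\oplus\mathbb Z\epsilon\oplus L_1^*,\qquad V_2=L_2\oplus L_2^*,\qquad Q(\epsilon)=1.$$
Their ranks are $n$ and $n+1$ in some order, where $n=a+b-1$.

Let $\mathcal Y$ be the smooth projective scheme of isotropic rank $n$ summands $\mathcal L\subset V_1\oplus V_2$. Define determinantal subschemes $C_1,\dots,C_n$ of $\mathcal Y$ by
$$C_{2j+1}=\{\operatorname{rk}(\mathcal L\to V_1)\le a-1+j\},\qquad C_{2j+2}=\{\operatorname{rk}(\mathcal L\to V_2)\le b+j\}.$$
Blow them up successively as in A.1, and call the result $\widetilde{\mathcal Y}$.

**Proposition.** *The scheme $\widetilde{\mathcal Y}$ is a log homogeneous compactification of $\mathcal Y-C_n$ for $\mathrm{SO}(V_1)\times\mathrm{SO}(V_2)$.*

*Proof.* Let $\mathcal Y^\circ$ be the open set where $\mathcal L$ projects isomorphically to $L_1\oplus L_2$. Its translates under $\mathrm O(V_1)\times\mathrm O(V_2)$ cover every geometric fiber. Otherwise the complement would contain a point fixed by the maximal torus. Such a point is a sum of weight lines, so it is a translate of $L_1\oplus L_2$. It therefore suffices to work over $\mathcal Y^\circ$.

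View $z\in M_{a,b}$ as a pair consisting of $\lambda\in L_2^*$ and $A:L_2\to L_1^*$. Put
$$\mathcal L_z=\{\,l_1-{}^tAl_1\mid l_1\in L_1\}\oplus\{\,l_2+\lambda(l_2)\epsilon+Al_2-\lambda(l_2)\lambda\mid l_2\in L_2\}.$$
Let $N_k\subset\mathrm{SO}(V_k)$ be the unipotent radical of the stabilizer of $L_k^*$. We claim that $N_1\times N_2\times M_{a,b}\to\mathcal Y^\circ$ is an isomorphism.

A point of $\mathcal Y^\circ$ is the graph of a linear form $\lambda$ and a bilinear form $\beta$ on $L_1\oplus L_2$, subject to $\beta(l,l)=-\lambda(l)^2$. A unique element of $N_1$ kills their restrictions to $L_1$. Then $\beta+\lambda\otimes\lambda$ is alternating on $L_2$, and a unique element of $N_2$ kills it. What remains is some $\mathcal L_z$. This proves the claim.

The projections of $\mathcal L_z$ to $V_1$ and $V_2$ reduce by elementary operations to the sum of an identity matrix and $z$ or ${}^tA$, respectively. So the $C_j$ restrict to those of A.1. The preimage of $\mathcal Y^\circ$ in $\widetilde{\mathcal Y}$ is thus $N_1\times N_2\times\widetilde M_{a,b}$. This gives smoothness and 1.3.a).

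For 1.3.b), the groups $N_1$ and $N_2$ account for the first two factors. The group $\mathrm{GL}(L_1)\times\mathrm{GL}(L_2)$ gives all the vector fields of $H_{a,b}$, except those that add a row of $A$ to $\lambda$.

To obtain these, let $d\in L_1$, and put $\zeta={}^tAd\in L_2^*$. The root vector $x\mapsto B(x,d)\epsilon-B(x,\epsilon)d$ of $\mathrm{SO}(V_1)$ kills the first summand of $\mathcal L_z$. On the second summand, modulo $\mathcal L_z$, it is
$$l_2\longmapsto\zeta(l_2)\epsilon-2\lambda(l_2)\zeta.$$
The tangent vector that moves $\lambda$ in the direction $\zeta$ is
$$l_2\longmapsto\zeta(l_2)\epsilon-\zeta(l_2)\lambda-\lambda(l_2)\zeta.$$
Their difference is the alternating form $\zeta\wedge\lambda\in\operatorname{Lie}N_2$, which depends regularly on $z$. So the remaining vector fields are generated as well, and A.1 completes the proof. ∎

**A.3.** Let $W\subset V$ and $X$ be as in 2.1.

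**Theorem.** *The scheme $X$ has a log homogeneous compactification for $\mathrm{SO}(V)\times\mathrm{SO}(W)$.*

*Proof.* Perform the construction of A.2 over $\mathcal A$, with $V$ and $-W$ in place of $V_1$ and $V_2$, in the order given by parity. The complement of $C_n$ consists of the graphs of isometric maps $W\to V$, so it is $X$.

After a faithfully flat extension of $\mathcal A$, both spaces become the split ones of A.2. The extension is flat over $\mathbb Z$, and blowups commute with flat base change. So the required properties descend from A.2. ∎
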